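\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{Luzin's Problem for Spherical Harmonics and for\\ Riesz Means of Eigenfunction Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We solve Luzin's problem on convergence to $+\infty$ for series of Laplace eigenfunctions on every compact real-analytic Riemannian manifold.
  For arbitrary real coefficients and at almost every point, the partial sums are either bounded or unbounded in both directions.
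  The same holds for the Riesz means of every order, and in the bounded case all means of higher order converge.
  As applications, no series of spherical harmonics, and no series of Dirichlet eigenfunctions of a smooth bounded domain, tends to $+\infty$ on a set of positive measure.
\end{abstract}

\section{Introduction}

Let $M$ be a compact connected smooth Riemannian manifold of dimension $d \geq 1$, with the Dirichlet condition imposed on the boundary if there is one.
Let $0 < \lambda_1^2 \leq \lambda_2^2 \leq \cdots$ be the positive eigenvalues of $-\Delta$, with real orthonormal eigenfunctions $e_j$.
We always allow a constant term, and so put $\lambda_0 = 0$ and $e_0 = 1$.
To a formal series $\sum_{j \geq 0} a_j e_j$ and a number $\alpha \geq 0$ we attach the Riesz means
\begin{equation*}
  S_t^\alpha(x) := \sum_{\lambda_j \leq t} \Big(1 - \frac{\lambda_j^2}{t^2}\Big)^\alpha a_j e_j(x), \qquad t > 0.
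\end{equation*}
The means $S_t^0$ are the partial sums.
Nothing is assumed about the size of the coefficients.

Luzin~\cite{Luzin} asked in 1915 whether a trigonometric series can converge to $+\infty$ on a set of positive measure.
Luzin and Privalov~\cite{LP} showed that such a series can be Abel summable to $+\infty$ almost everywhere, and Menshov~\cite{Menshov} showed that it can tend to $+\infty$ in measure.
The question was answered in 1988 by Konyagin~\cite{Konyagin}, who proved that the set where the partial sums are bounded below but not above has measure zero.
Convergence to $+\infty$ has also been excluded for Haar and Walsh series by Talalyan and Arutyunyan~\cite{TA}, with a martingale treatment by Gundy~\cite{Gundy}, and for Franklin series by Gevorkyan~\cite{Gevorkyan}.
Orthogonality alone does not suffice, as Ovsepyan and Talalyan~\cite{OT} showed.

To our knowledge the problem has remained open for series of spherical harmonics on $\mathbb{S}^2$, and for eigenfunction series on curved manifolds in general.
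One difficulty is that eigenfunctions can concentrate on thin sets.
For example, $\sum_k e^{\sqrt{k}} \Re (x_1 + i x_2)^k$ converges everywhere on $\mathbb{S}^2$ off the equator.
So even convergence almost everywhere gives no polynomial bound for the coefficients, and one must rule out that very large negative values on a thin set pay for positivity elsewhere.

In Section~\ref{sec:main} we settle the problem whenever the metric is real-analytic in the interior of $M$, for the Riesz means of every order.
At almost every point, $S_t^\alpha(x)$ is either bounded or takes arbitrarily large values of both signs.
In Section~\ref{sec:applications} we specialize to spheres and to Euclidean domains, and we treat complex coefficients.
Konyagin's theorem is the case of partial sums on the circle, and it is not used in the proof.

The main step is Proposition~\ref{prop:growth}, which controls the means on all of $M$ by their values at a single density point of the set where they are positive.
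Section~\ref{sec:bounds} collects the analytic bounds that it needs, and Section~\ref{sec:growth} proves it.
Where the means do not change sign, the local average of their absolute value is close to their local average, in which the high frequencies cancel.
This bounds the high frequencies by the low ones, but only at points near which the means do not grow too quickly.
An argument in the manner of Donnelly and Fefferman~\cite{DF} shows that most points are of this kind, and a Remez inequality then carries the bound to the others.

\section{Two-Sided Oscillation of Riesz Means}
\label{sec:main}

We write $|E|$ for the measure of a set and $B(x,r)$ for a closed geodesic ball.

\begin{theorem}\label{thm:main}
  Suppose that the metric of $M$ is real-analytic in the interior of $M$.
  Let $\{a_j\}_{j \geq 0}$ be any sequence of real numbers and let $\alpha \geq 0$.
  Then for almost every $x \in M$ one of the following holds:
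  \begin{enumerate}
    \item $S_t^\alpha(x)$ is bounded, and for every $\beta > \alpha$ the means $S_t^\beta(x)$ tend to a finite limit as $t \to \infty$;
    \item $\limsup_{t \to \infty} S_t^\alpha(x) = +\infty$ and $\liminf_{t \to \infty} S_t^\alpha(x) = -\infty$.
  \end{enumerate}
  In particular, the set where $S_t^\alpha(x) \to +\infty$ has measure zero.
\end{theorem}

\begin{remark}
  The examples in~\cite{LP, Menshov} show that the last assertion fails for Abel means and for subsequences of the partial sums.
  One cannot in general take $\beta = \alpha$ in (1), because Marcinkiewicz constructed a Fourier series which diverges boundedly almost everywhere~\cite[Chapter VIII]{Zygmund}.
  We do not know whether the theorem holds for all smooth metrics.
\end{remark}

Put $\gamma = 2\alpha + 2$, and let $\nu_t$ be the probability measure $\gamma t^{-\gamma} \tau^{\gamma - 1} d\tau$ on $(0,t]$.
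Then $S_t^{\alpha+1} = \int S_\tau^\alpha \, d\nu_t(\tau)$, and we compare this with
\begin{equation*}
  A_t(x) := \int |S_\tau^\alpha(x)| \, d\nu_t(\tau).
\end{equation*}
Note that $t^\gamma A_t$ is nondecreasing in $t$, so that $A_{t/2} \leq 2^\gamma A_t$.
The following proposition is proved in Section~\ref{sec:growth}.

\begin{proposition}\label{prop:growth}
  Let $M$ be as in Theorem~\ref{thm:main}, and let $E$ be a compact subset of its interior on which $S_t^\alpha \geq 1$ for all $t > 0$.
  Let $0 < \epsilon < |E|$.
  After $a_0$ has been suitably increased, there are a compact set $F \subset E$ with $|E \setminus F| < \epsilon$ and constants $C_0, D, T_0$ such that the following hold uniformly for $x \in F$.
  \begin{enumerate}
    \item For all $t > 0$ and $y \in M$,
    \begin{equation}\label{eq:growth}
      A_t(y) + |S_t^\alpha(y)| \leq C_0 A_{t/2}(x) e^{D t \dist(x,y)}.
    \end{equation}
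    \item If $t > 0$, $T \geq T_0$ and $\dist(x,y) \leq 1/T$, then
    \begin{equation*}
      |\nabla S_t^{\alpha+1}(y)| \ll (t+T) A_t(x) e^{Dt/T}.
    \end{equation*}
    \item For each $R \geq 1$ there are $c_R, t_R > 0$ such that $S_t^{\alpha+1}(y) \geq c_R A_t(x)$ whenever $t \geq t_R$ and $\dist(x,y) \leq R/t$.
  \end{enumerate}
\end{proposition}

We deduce the theorem from the proposition by passing to the heat equation in a sawtooth region over $F$, as Calder\'on~\cite{Calderon} and Carleson~\cite{Carleson} did for harmonic functions.
The next two lemmas are in the setting of the proposition, and their implied constants may depend on the series and on $F$.

Taking $y = x$ in~\eqref{eq:growth} gives $A_t(x) \leq C_0 A_{t/2}(x)$.
Together with the monotonicity of $t^\gamma A_t$, this shows that for some $\gamma' > 0$,
\begin{equation}\label{eq:regular}
  A_{\sigma T}(x) \ll (\sigma^{-\gamma} + \sigma^{\gamma'}) A_T(x) \qquad (x \in F, \ \sigma > 0, \ T > 0).
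\end{equation}
Hence $\max_M |S_t^{\alpha+1}| \ll e^{Ct}$ for $t \geq 1$, by~\eqref{eq:growth}.
Pairing $S_{2\lambda_j}^{\alpha+1} - a_0$ with $e_j$ gives $a_j \ll e^{2C\lambda_j}$.
Therefore
\begin{equation*}
  u(y,s) := \sum_{j \geq 0} a_j e^{-\lambda_j^2 s} e_j(y)
\end{equation*}
converges absolutely for $s > 0$ and solves $\partial_s u = \Delta u$.
Termwise integration shows that for every $\beta \geq 0$,
\begin{equation}\label{eq:heat}
  u(y, T^{-2}) = \frac{2}{\Gamma(\beta+1)} \int_0^\infty S_{\sigma T}^\beta(y) \, \sigma^{2\beta+1} e^{-\sigma^2} d\sigma.
\end{equation}

\begin{lemma}\label{lem:cone}
  There are $c, s_0 > 0$ such that if $x \in F$, $s = T^{-2} \leq s_0$ and $\dist(x,y) \leq \sqrt{s}$, then
  \begin{equation*}
    c A_T(x) \leq u(y,s) \ll A_T(x), \qquad |\nabla u(y,s)| \ll T A_T(x).
  \end{equation*}
\end{lemma}

\begin{proof}
  Use~\eqref{eq:heat} with $\beta = \alpha + 1$.
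  By parts (1) and (2) of Proposition~\ref{prop:growth} and by~\eqref{eq:regular},
  \begin{equation}\label{eq:integrand}
    |S_{\sigma T}^{\alpha+1}(y)| + T^{-1} |\nabla S_{\sigma T}^{\alpha+1}(y)| \ll (1+\sigma) (\sigma^{-\gamma} + \sigma^{\gamma'}) e^{D\sigma} A_T(x).
  \end{equation}
  The right side is integrable against $\sigma^{\gamma+1} e^{-\sigma^2}$, which gives both upper bounds.

  For the lower bound let $T$ be large.
  By part (3) with $R = 1$ and by~\eqref{eq:regular}, the range $\frac12 \leq \sigma \leq 1$ contributes at least $3c A_T(x)$ for some $c > 0$.
  Using~\eqref{eq:integrand}, fix $R \geq 1$ so that the range $\sigma > R$ contributes at most $c A_T(x)$ in absolute value.
  The integrand is positive for $t_R/T \leq \sigma \leq R$, by part (3) again.
  The range $\sigma < t_R/T$ contributes $o(1)$ as $T \to \infty$, because $S_t^{\alpha+1}$ is uniformly bounded for $t \leq t_R$.
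  Since $A_T(x) \geq 1$, the lemma follows.
\end{proof}

We take $s_0$ small enough that the $2\sqrt{s_0}$-neighborhood of $F$ has its closure in the interior of $M$.

\begin{lemma}\label{lem:maximal}
  For almost every $x \in F$ we have $\sup_{T > 0} A_T(x) < \infty$.
\end{lemma}

\begin{proof}
  On the region $\{(y,s) : 0 < s \leq s_0, \ \dist(y,F) \leq \sqrt{s}\}$ put $v = \log(u/c)$.
  By Lemma~\ref{lem:cone},
  \begin{equation*}
    v \geq 0, \qquad |\nabla v| \ll s^{-1/2}, \qquad \partial_s v = \Delta v + |\nabla v|^2.
  \end{equation*}
  Fix a smooth nonincreasing function $\chi$ which is $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$.
  Let $\delta$ be any positive $1$-Lipschitz function on $M$ with $\delta(y) \geq \dist(y,F)$, and put $\psi(y,s) = \chi(\delta(y)/\sqrt{s})$.
  Then $\psi$ vanishes for small $s$, and $s^{-1/2} |\nabla \psi| \leq 4 \partial_s \psi$.
  Integration by parts over $M \times (0,s_0)$ gives
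  \begin{equation}\label{eq:green}
    \iint v \, \partial_s \psi = \int_M (\psi v)(y,s_0) \, dy - \iint \psi |\nabla v|^2 + \iint \nabla \psi \cdot \nabla v \leq C.
  \end{equation}
  Here $C$ does not depend on $\delta$, since the last integral is $\ll \iint \partial_s \psi \leq |M|$.

  Let $\Lambda$ be large, and let $Z$ be a compact set of points $x \in F$ at which $A_{1/r}(x) > \Lambda$ for some $r \leq \sqrt{s_0}/2$.
  By Vitali's lemma there are finitely many disjoint balls $B(x_i,r_i)$ of this kind whose total measure is $\gg |Z|$.
  Choose
  \begin{equation*}
    \delta(y) = \max\Big\{ \dist(y,F), \ \max_i \big(r_i - \dist(y,x_i)\big), \ \tfrac12 \min_i r_i \Big\}.
  \end{equation*}
  If $y \in B(x_i, r_i/4)$, then $\frac34 r_i \leq \delta(y) \leq r_i$.
  For such $y$ we have $\int_0^{s_0} \partial_s \psi \, ds = 1$, and $\partial_s \psi$ vanishes unless $\frac34 r_i \leq \sqrt{s} \leq 2r_i$.
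  In this range $u(y,s) \gg \Lambda$, by Lemma~\ref{lem:cone} and~\eqref{eq:regular}.
  As $v \, \partial_s \psi \geq 0$ everywhere, \eqref{eq:green} gives $|Z| \ll 1/\log \Lambda$.
  Now let $\Lambda \to \infty$, and note that $A_T$ is bounded when $T$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Since the series may be replaced by its negative, it is enough to prove (1) at almost every point where $\liminf S_t^\alpha > -\infty$.
  These points form the union of the closed sets $\{\inf_t S_t^\alpha \geq -k\}$ over $k \in \mathbb{N}$.
  A change in $a_0$ does not affect (1), so it suffices to prove (1) almost everywhere on each set $F$ given by Proposition~\ref{prop:growth}.

  For $x \in F$ we have $1 \leq S_t^\alpha(x) \leq C_0 A_{t/2}(x)$.
  Lemma~\ref{lem:maximal} therefore shows that $S_t^\alpha(x)$ is bounded for almost every $x \in F$.
  It also shows that $F$ is, up to a null set, a countable union of compact sets $F'$ on which $A_T$ is bounded uniformly in $T$.

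  Fix such an $F'$.
  By Lemma~\ref{lem:cone} there is a $Q$ such that $0 < u \leq Q$ on
  \begin{equation*}
    \Omega = \{(y,s) : 0 < s \leq s_0, \ \dist(y,F') \leq \sqrt{s}\}.
  \end{equation*}
  Let $h = e^{s\Delta} 1_{M \setminus F'}$.
  The Gaussian lower bound for the heat kernel gives $h \geq c' > 0$ on the part of $\Omega$ where $\dist(y,F') = \sqrt{s}$.
  For $0 < \eta < s_0$, choose a continuous $f_\eta : M \to [0,Q]$, supported in the interior, which equals $u(\cdot,\eta)$ where $\dist(y,F') \leq \sqrt{\eta}$.
  The maximum principle gives
  \begin{equation*}
    |u - e^{(s-\eta)\Delta} f_\eta| \leq (Q/c') h \qquad \text{on } \Omega \cap \{s \geq \eta\}.
  \end{equation*}
  If $f \in L^\infty(M)$ is a weak-$*$ limit point of $f_\eta$ as $\eta \to 0$, then $|u - e^{s\Delta} f| \leq (Q/c') h$ on $\Omega$.
  At the common Lebesgue points $x \in F'$ of $f$ and $1_{M \setminus F'}$, it follows that $u(x,s) \to f(x)$ as $s \to 0$.

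  Finally take $\beta = \alpha$ in~\eqref{eq:heat}.
  The function $S_t^\alpha(x)$ is bounded, and the Mellin transform $\Gamma(\alpha + 1 + i\xi/2)/\Gamma(\alpha+1)$ of the kernel has no real zeros $\xi$.
  By Wiener's Tauberian theorem, $\int_0^\infty S_{\sigma T}^\alpha(x) k(\sigma) \, d\sigma \to f(x)$ for every integrable $k$ of integral $1$.
  For $\beta > \alpha$ the mean $S_T^\beta(x)$ has this form, with $k$ a multiple of $\sigma^{2\alpha+1}(1-\sigma^2)^{\beta-\alpha-1}$ on $(0,1)$.
\end{proof}

\section{Spheres, Domains, and Complex Coefficients}
\label{sec:applications}

On the round sphere the eigenspaces are the spaces of spherical harmonics of a given degree.
Taking $\alpha = 0$ in Theorem~\ref{thm:main} gives the following.

\begin{corollary}
  For each $k \geq 0$ let $Y_k$ be a real spherical harmonic of degree $k$ on $\mathbb{S}^d$.
  At almost every point, the sums $\sum_{k \leq n} Y_k$ are either bounded or have upper limit $+\infty$ and lower limit $-\infty$.
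\end{corollary}

The theorem does not require the boundary to be analytic.
Since the values of $S_t^0$ form a subsequence of the partial sums indexed by $j$, we also obtain the following.

\begin{corollary}
  Let $\{e_j\}$ be an orthonormal basis of real Dirichlet eigenfunctions of a smooth bounded domain in $\mathbb{R}^d$, in order of nondecreasing eigenvalue.
  No real series $\sum a_j e_j$ converges to $+\infty$ on a set of positive measure.
\end{corollary}

For complex sequences, Hulse, Kuan, Lowry-Duda and Walker~\cite{HKLW} replace sign changes by escape from wedges.
Here we call any closed sector $\{z_0 + re^{i\theta} : r \geq 0, \ \theta_1 \leq \theta \leq \theta_2\}$ with $0 \leq \theta_2 - \theta_1 < \pi$ a wedge.

\begin{corollary}
  Let $M$ and $\alpha$ be as in Theorem~\ref{thm:main}, and let the $a_j$ be complex.
  For almost every $x$, either $S_t^\alpha(x)$ is bounded, or it lies outside any given wedge for arbitrarily large $t$.
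\end{corollary}

\begin{proof}
  Apply Theorem~\ref{thm:main} to the coefficients $\Re(e^{-i\phi} a_j)$ for all rational $\phi$, and discard the exceptional sets.
  Suppose that $S_t^\alpha(x)$ eventually stays in a wedge.
  Then $\Re(e^{-i\phi} S_t^\alpha(x))$ is bounded below, and hence bounded, for each rational $\phi$ in $(\theta_2 - \frac{\pi}{2}, \theta_1 + \frac{\pi}{2})$.
  Two such values of $\phi$ show that $S_t^\alpha(x)$ is bounded.
\end{proof}

\section{Analytic Bounds for Riesz Means}
\label{sec:bounds}

Fix a compact set $E$ in the interior of $M$.
Choose $r_0 > 0$ so that the closed $4r_0$-neighborhood of $E$ lies in the interior.
We take $r_0$ small enough that, for $\dist(x,E) \leq r_0$, normal coordinates on $B(x,2r_0)$ distort lengths and volumes by a factor of at most $2$, and the coefficients of the metric in these coordinates have uniformly bounded holomorphic extensions to the complex ball of radius $2r_0$.
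From now on constants may depend on $M$, $E$ and $\alpha$, but not on the $a_j$.
No positivity is assumed in this section.

Let $\nu_t^*$ be the sum of $\nu_t$ and the unit mass at $t$, and put
\begin{equation*}
  G_t := A_t + |S_t^\alpha| = \int |S_\tau^\alpha| \, d\nu_t^*(\tau).
\end{equation*}
Let $n = \lceil \alpha \rceil + 2$.
For a smooth function $\mu$ on $[0,t^2]$, let $\mu(-\Delta)$ multiply $e_j$ by $\mu(\lambda_j^2)$, and for $0 \leq \sigma \leq t$ write
\begin{equation*}
  \|\mu\|_\sigma := \sum_{i=0}^n t^{2i} \max_{\sigma^2 \leq p \leq t^2} |\mu^{(i)}(p)|.
\end{equation*}

\begin{lemma}\label{lem:multiplier}
  At every point of $M$,
  \begin{equation*}
    \int |\mu(-\Delta) S_\tau^\alpha| \, d\nu_t^*(\tau) \ll \int \|\mu\|_\sigma |S_\sigma^\alpha| \, d\nu_t^*(\sigma).
  \end{equation*}
\end{lemma}

\begin{proof}
  Let $0 < w \leq t^2$ and $k = \lceil \alpha \rceil$.
  For $0 \leq v \leq w$ put
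  \begin{equation*}
    g(v) = (w-v)^\alpha \big(\mu(v) - \mu(w)\big) = -(w-v)^{\alpha+1} \int_0^1 \mu'\big(v + \theta(w-v)\big) \, d\theta.
  \end{equation*}
  Then $g, \ldots, g^{(k)}$ vanish at $w$, and $g^{(k+1)}(p) \ll t^{-2} (w-p)^{\alpha-k} \|\mu\|_{\sqrt{p}}$.
  Taylor's formula gives
  \begin{equation*}
    g(v) = \frac{(-1)^{k+1}}{k!} \int_v^w g^{(k+1)}(p) (p-v)^k \, dp.
  \end{equation*}
  If $\alpha < k$, write $(p-v)^k$ as a constant multiple of $\int_v^p (p-q)^{k-\alpha-1} (q-v)^\alpha dq$, exchange the integrals, and note that $\int_q^w (w-p)^{\alpha-k} (p-q)^{k-\alpha-1} dp$ is a constant.
  Whether or not $\alpha = k$, we obtain
  \begin{equation*}
    g(v) = \int_v^w \kappa_w(q) (q-v)^\alpha \, dq, \qquad \kappa_w(q) \ll t^{-2} \|\mu\|_{\sqrt{q}}.
  \end{equation*}
  Set $v = \lambda_j^2$, multiply by $a_j e_j$, and sum over $\lambda_j^2 \leq w$.
  With $W_q = q^\alpha S_{\sqrt{q}}^\alpha$, the result is
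  \begin{equation*}
    \mu(-\Delta) W_w = \mu(w) W_w + \int_0^w \kappa_w(q) W_q \, dq.
  \end{equation*}
  Take absolute values.
  Integrating against $(\alpha+1) t^{-\gamma} dw$ over $(0,t^2]$ bounds the contribution of $\nu_t$.
  Setting $w = t^2$ and dividing by $t^{2\alpha}$ bounds that of the point mass.
\end{proof}

We use two published results.
The first is the interior analyticity estimate for elliptic equations~\cite{MN}.
A solution in the unit ball of a linear elliptic equation with analytic coefficients extends holomorphically to a complex neighborhood of the center, where it is bounded by a constant times its $L^1$ norm.
The neighborhood and the constant depend only on the dimension and on the ellipticity and analyticity bounds of the coefficients.
The second is the spectral inequality~\cite{JL, LZ}.
For each nonempty open $V \subset M$ there is a $C$ such that
\begin{equation}\label{eq:spectral}
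  \|f\|_{L^2(M)} \leq C e^{Ct} \|f\|_{L^2(V)}
\end{equation}
whenever $f$ is a linear combination of the $e_j$ with $0 < \lambda_j \leq t$.

\begin{lemma}\label{lem:extension}
  There is a constant $b \geq 4$ with the following property.
  Let $t > 0$, $\dist(x,E) \leq r_0$ and $0 < L \leq r_0/b$.
  In normal coordinates at $x$, the functions $S_\tau^\alpha$ extend holomorphically to the polydisc $\{|z_i| < 4L\}$, and on it
  \begin{equation}\label{eq:extension}
    G_t(z) \ll e^{2btL} L^{-d} \int_{B(x,bL)} G_t.
  \end{equation}
  Further, for each $\rho > 0$ there is a $C_\rho$ such that for $x \in E$ and $t \geq 1 + \lambda_1$,
  \begin{equation}\label{eq:global}
    \max_M G_t \leq e^{C_\rho t} \max_{B(x,\rho)} G_t.
  \end{equation}
\end{lemma}

\begin{proof}
  We add a variable, as in~\cite{Lin, JL}.
  The function $\cosh(s\sqrt{-\Delta}) S_\tau^\alpha(y)$ is annihilated by $\Delta + \partial_s^2$.
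  Rescale by $bL$ and apply the analyticity estimate.
  If $b$ is large enough, then $S_\tau^\alpha$ extends to the polydisc and is bounded there by
  \begin{equation*}
    C L^{-d-1} \int_{-bL}^{bL} \int_{B(x,bL)} |\cosh(s\sqrt{-\Delta}) S_\tau^\alpha(y)| \, dy \, ds.
  \end{equation*}
  For $\mu(p) = \cosh(s\sqrt{p})$, the power series gives $|\mu^{(i)}| \leq s^{2i} e^{t|s|}$ on $[0,t^2]$, so $\|\mu\|_0 \ll e^{2t|s|}$.
  Integrating in $\tau$ and using Lemma~\ref{lem:multiplier} proves~\eqref{eq:extension}.

  Let $G_t$ attain its maximum on $M$ at $y_0$, and put $P = \int \sgn(S_\tau^\alpha(y_0)) S_\tau^\alpha \, d\nu_t^*(\tau)$.
  Then $P(y_0) = G_t(y_0)$ and $|P| \leq G_t$.
  We have $P = a + f$ with $|a| \leq 2|a_0|$ and $f$ as in~\eqref{eq:spectral}.
  Since $S_\tau^\alpha = a_0$ for $\tau < \lambda_1$, we have $|a_0| \leq (t/\lambda_1)^\gamma \min_M G_t$.
  Now~\eqref{eq:global} follows from~\eqref{eq:spectral} and the standard bound $\|f\|_\infty \ll t^{d/2} \|f\|_2$.
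  The constant is uniform in $x$, because each $B(x,\rho)$ contains one of finitely many fixed open sets.
\end{proof}

The remaining two lemmas concern the polydisc $\mathcal{P} = \{z \in \mathbb{C}^d : |z_i| < 4\}$ and the closed unit ball $\mathcal{B} \subset \mathbb{R}^d$.

\begin{lemma}\label{lem:remez}
  For each $\theta > 0$ there is an $\eta > 0$ with the following property.
  Let $g$ be holomorphic on $\mathcal{P}$ and real at real points, with $|g| \leq e^N$ and $N \geq 1$.
  If $Y \subset \mathcal{B}$ is measurable and $|Y| \geq (1-\eta)|\mathcal{B}|$, then
  \begin{equation*}
    \max_{\mathcal{B}} |g| \leq 3 e^{\theta N} \max\Big(1, \sup_Y |g|\Big).
  \end{equation*}
\end{lemma}

\begin{proof}
  By Cauchy's inequality, the homogeneous part of $g$ of degree $k$ is at most $e^N 4^{-k}$ on $\mathcal{B}$.
  So the Taylor polynomial $p$ of degree $\ell = \lceil N \rceil \leq 2N$ satisfies $|g - p| \leq 1$ on $\mathcal{B}$.
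  The Remez inequality of Brudnyi and Ganzburg~\cite{BG} states that
  \begin{equation*}
    \max_{\mathcal{B}} |p| \leq T_\ell\Big(\frac{1 + \eta^{1/d}}{1 - \eta^{1/d}}\Big) \sup_Y |p|,
  \end{equation*}
  where $T_\ell$ is the Chebyshev polynomial.
  As $T_\ell(v) \leq (v + \sqrt{v^2-1})^\ell$ for $v \geq 1$, the factor is at most $e^{\theta N}$ when $\eta$ is small.
\end{proof}

The next lemma is a form, for plurisubharmonic functions, of the principle in~\cite{DF} that an analytic function has bounded growth on most cubes at its natural scale.

\begin{lemma}\label{lem:most}
  Let $U$ be continuous and plurisubharmonic on $\mathcal{P}$, with $0 \leq U \leq N$.
  If $0 < h \leq \frac{1}{10}$ and $\Lambda > 0$, then
  \begin{equation*}
    \Big| \Big\{ y \in [-1,1]^d : \max_{w \in \mathbb{C}^d, \ |w_i| \leq h} U(y+w) > U(y) + \Lambda \Big\} \Big| \ll \frac{Nh}{\Lambda}.
  \end{equation*}
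\end{lemma}

\begin{proof}
  First let $d = 1$, and suppose only that $U$ is defined for $|z| < 3.9$.
  The Riesz measure $\omega$ of $U$ on $\{|\zeta| < 3\}$ has mass $O(N)$.
  On this disc $U$ is the sum of $\int \log|z - \zeta| \, d\omega(\zeta)$ and a harmonic function.
  The harmonic function has $L^1$ norm $O(N)$, and so has gradient $O(N)$ for $|z| \leq 2$.

  Put $\zeta^* = \zeta + ih$ if $\Im \zeta \geq 0$, and $\zeta^* = \zeta - ih$ otherwise.
  For real $y$ we have $|y - \zeta^*| \geq \max(h, |y - \zeta|)$.
  We claim that for $|w| \leq h$,
  \begin{equation}\label{eq:log}
    \log\Big|1 + \frac{w}{y - \zeta}\Big| \leq \Re \frac{w}{y - \zeta^*} + C \log\Big(1 + \frac{h^2}{|y - \zeta|^2}\Big).
  \end{equation}
  When $|y - \zeta| \geq 2h$, this follows from $\log|1+a| \leq \Re a + \frac12 |a|^2$, since replacing $\zeta$ by $\zeta^*$ changes $w/(y-\zeta)$ by at most $h^2/|y-\zeta|^2$.
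  When $|y - \zeta| < 2h$, it holds because the left side is at most $\log(1 + h/|y-\zeta|)$ and the first term on the right is at least $-1$.

  The last term of~\eqref{eq:log} has integral $O(h)$ over $y \in \mathbb{R}$.
  Hence
  \begin{equation*}
    \max_{|w| \leq h} U(y+w) - U(y) \leq h \Big| \int \frac{d\omega(\zeta)}{y - \zeta^*} \Big| + Q(y),
  \end{equation*}
  where $Q \geq 0$ and $\int_{-1}^1 Q \ll Nh$.
  The function $p(y) = \int |\Im \zeta^*| \, |y - \zeta^*|^{-2} d\omega(\zeta)$ has norm $O(N)$ in $L^1(\mathbb{R})$.
  The imaginary part of the Cauchy integral above is at most $p$ in absolute value, and its real part is the Hilbert transform of $p$.
  The case $d = 1$ now follows from Chebyshev's inequality and the weak type $(1,1)$ of the Hilbert transform.

  For general $d$, let $U_j(z)$ be the maximum of $U(z+w)$ over $|w_1|, \ldots, |w_j| \leq h$, with the other coordinates of $w$ equal to zero.
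  Each $U_j$ is continuous and plurisubharmonic for $|z_i| < 3.9$, with values in $[0,N]$.
  Apply the case $d = 1$ to $U_{j-1}$ in the $j$th variable.
  By Fubini's theorem, $U_j - U_{j-1} \leq \Lambda/d$ outside a subset of $[-1,1]^d$ of measure $O(Nh/\Lambda)$.
  Summing over $j$ finishes the proof.
\end{proof}

\section{Growth near Points of Density}
\label{sec:growth}

Now assume the hypotheses of Proposition~\ref{prop:growth}.
Apply the Lebesgue density theorem and Egorov's theorem twice.
This gives compact sets $F \subset E_1 \subset E$ with $|E \setminus F| < \epsilon$, and a nondecreasing function $\omega(r) \geq r$ which tends to $0$ with $r$, such that for $0 < r \leq r_0$,
\begin{equation}\label{eq:density}
  \begin{split}
    |B(y,r) \setminus E| &\leq \omega(r) r^d \qquad (y \in E_1), \\
    |B(x,r) \setminus E_1| &\leq \omega(r) r^d \qquad (x \in F).
  \end{split}
\end{equation}
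The absence of sign changes on $E$ enters through the next lemma.

\begin{lemma}\label{lem:local}
  Let $q = d + 2n$.
  There are constants $K \geq 4$ and $C_1 \geq 1$ such that for $y \in E_1$ and $K/t \leq r \leq r_0$,
  \begin{equation*}
    \max_{B(y,r/4)} G_t \leq C_1 (tr)^q \Big( A_{t/2}(y) + \omega(r) \max_{B(y,r)} G_t \Big).
  \end{equation*}
\end{lemma}

\begin{proof}
  Let $\varphi(|z|)$ be a smooth function on $\mathbb{R}^d$ which is positive in the open unit ball and zero outside it.
  Write its Fourier transform as $m(|\xi|^2)$, with $m$ a Schwartz function.
  The even function $\lambda \mapsto m(\lambda^2)$ has Fourier transform supported in $[-1,1]$.
  By finite propagation speed for the wave equation, $m(-r^2\Delta)$ is given at $y$ by a kernel supported in $B(y,r)$, which depends only on the metric in that ball.
  By the semiclassical functional calculus~\cite[Section 14.3]{Zworski}, this kernel is $r^{-d}\big(\varphi(\dist(y,z)/r) + O(r)\big)$.

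  Put $P = \int S_\tau^\alpha \, d\nu_t^*(\tau)$.
  Then $P = G_t$ on $E$, and $|P| \leq G_t$ everywhere.
  So by~\eqref{eq:density},
  \begin{equation}\label{eq:signed}
    r^{-d} \int_{B(y,r/2)} G_t \ll |m(-r^2\Delta) P(y)| + \omega(r) \max_{B(y,r)} G_t.
  \end{equation}
  Let $tr \geq 4$ and $\mu(p) = m(r^2 p)$.
  Then $\|\mu\|_\sigma \ll (tr)^{2n}$ for all $\sigma$, while $\|\mu\|_\sigma \ll (tr)^{-d-1}$ for $\sigma \geq t/2$ by the rapid decay of $m$ and its derivatives.
  Lemma~\ref{lem:multiplier} gives
  \begin{equation}\label{eq:cancel}
    |m(-r^2\Delta) P(y)| \ll (tr)^{2n} A_{t/2}(y) + (tr)^{-d-1} G_t(y).
  \end{equation}
  For $y' \in B(y,r/4)$, apply~\eqref{eq:extension} at $y'$ with $bL = 1/t$ to get $G_t(y') \ll t^d \int_{B(y,r/2)} G_t$.
  With~\eqref{eq:signed} and~\eqref{eq:cancel} this yields
  \begin{equation*}
    \max_{B(y,r/4)} G_t \ll (tr)^q A_{t/2}(y) + (tr)^{-1} G_t(y) + (tr)^d \omega(r) \max_{B(y,r)} G_t.
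  \end{equation*}
  If $tr \geq K$ and $K$ is large, the middle term is absorbed by the left side.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
  Let $\eta$ be given by Lemma~\ref{lem:remez} with $\theta = 1/(8b)$.
  By~\eqref{eq:density} we can fix $\rho \leq r_0/b$ so that, for $x \in F$ and $L \leq \rho$, the set $E_1$ fills all but a proportion $\eta/2$ of $B(x,L)$ in normal coordinates.
  Put $C_0 = 2C_1(80K)^q$.
  Below we take $D$ sufficiently large, and then $t_0$ sufficiently large in terms of $D$.
  Neither choice depends on the coefficients.
  We may therefore increase $a_0$ afterwards, so that all the values $S_\tau^\alpha(y)$ with $\tau \leq t_0$ and $y \in M$ lie in a single interval $[Q,2Q]$.

  \smallskip
  \emph{Part (1).}
  For $t \leq t_0$ we have $G_t \leq 4Q \leq 4A_{t/2}(x)$, so~\eqref{eq:growth} holds.
  By induction it is enough to prove~\eqref{eq:growth} for $t > t_0$, assuming it for $t/2$.
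  Fix $x \in F$.
  The assumption gives
  \begin{equation}\label{eq:induction}
    A_{t/2}(y) \leq 2^\gamma C_0 A_{t/2}(x) e^{Dt \dist(x,y)/2} \qquad (y \in M).
  \end{equation}
  Define
  \begin{equation*}
    H := \max_{y \in M} \ G_t(y) \exp\big( -D \max(t \dist(x,y), 20K) \big).
  \end{equation*}
  We claim that $H \leq A_{t/2}(x)$.
  Suppose instead that $H > A_{t/2}(x)$.
  Let the maximum be attained at $y_0$, and put $L = \max(\dist(x,y_0), 20K/t)$.
  Then
  \begin{equation}\label{eq:extremal}
    G_t(y_0) = H e^{DtL}, \qquad \max_{B(x,r)} G_t \leq H e^{Dtr} \quad \text{for all } r \geq 20K/t.
  \end{equation}
  We require $t_0 \geq 1 + \lambda_1 + 80K/\rho$.
  If $L > \rho$, then~\eqref{eq:extremal} gives $\max_M G_t \geq e^{Dt\rho/2} \max_{B(x,\rho/2)} G_t$, which contradicts~\eqref{eq:global} for large $D$.
  Thus $L \leq \rho$.

  Use normal coordinates at $x$ divided by $L$, so that $B(x,L)$ becomes $\mathcal{B}$.
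  Since $tL \geq 1$ and $D$ is large, \eqref{eq:extension} and~\eqref{eq:extremal} give
  \begin{equation*}
    G_t \leq H e^N \quad \text{on } \mathcal{P}, \qquad N := 2bDtL.
  \end{equation*}
  The continuous function $G_t$ is the supremum of the moduli of the holomorphic functions $\int \phi(\tau) S_\tau^\alpha \, d\nu_t^*(\tau)$, taken over Borel functions $\phi$ with $|\phi| \leq 1$.
  So $U = \log \max(G_t/H, 1)$ is plurisubharmonic, and $0 \leq U \leq N$.

  Apply Lemma~\ref{lem:most} with $h = 2K/(tL) \leq \frac{1}{10}$.
  The product $Nh = 4bDK$ does not depend on $t$ or $L$.
  Hence there is a $\Lambda$, also independent of $t$ and $L$, for which the exceptional set has measure at most $\eta |\mathcal{B}|/2$.
  Let $Y$ be the set of points of $E_1 \cap B(x,L)$ that are not exceptional.
  Then $|Y| \geq (1-\eta)|\mathcal{B}|$ in our coordinates, and
  \begin{equation*}
    \max_{B(y,K/t)} G_t \leq e^\Lambda \max(H, G_t(y)) \qquad (y \in Y).
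  \end{equation*}
  Take $t_0$ so large that $C_1 K^q \omega(K/t_0) e^\Lambda \leq \frac12$.
  If $y \in Y$ and $G_t(y) > H$, then Lemma~\ref{lem:local} with $r = K/t$ gives $G_t(y) \leq 2C_1 K^q A_{t/2}(y)$.
  By~\eqref{eq:induction} and our supposition on $H$, it follows that
  \begin{equation*}
    \sup_Y G_t \leq C_2 H e^{DtL/2}, \qquad C_2 := 2^{\gamma+1} C_0 C_1 K^q.
  \end{equation*}

  Now put $g = H^{-1} \int \sgn(S_\tau^\alpha(y_0)) S_\tau^\alpha \, d\nu_t^*(\tau)$.
  Then $|g| \leq G_t/H$ on $\mathcal{P}$ and $g(y_0) = e^{DtL}$.
  Since $\theta N = DtL/4$, Lemma~\ref{lem:remez} gives
  \begin{equation*}
    e^{DtL} \leq 3C_2 \, e^{DtL/4} e^{DtL/2}.
  \end{equation*}
  As $tL \geq 1$, this is false once $D > 4\log(3C_2)$.
  The claim is proved.

  The claim gives~\eqref{eq:growth} at once when $\dist(x,y) \geq 20K/t$.
  For the remaining $y$, apply Lemma~\ref{lem:local} at $x$ with $r = 80K/t$, and use the claim to bound the last term.
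  This gives
  \begin{equation*}
    \max_{B(x,20K/t)} G_t \leq C_1 (80K)^q \big(1 + \omega(80K/t) e^{80DK}\big) A_{t/2}(x) \leq C_0 A_{t/2}(x),
  \end{equation*}
  provided $t_0$ is large.
  This completes the induction.

  \smallskip
  \emph{Part (2).}
  Take $T_0 = 1/r_0$ and apply~\eqref{eq:extension} at $y$ with $bL = 1/(t+T)$.
  Since $|S_t^{\alpha+1}| \leq G_t$ on the polydisc, Cauchy's inequality and part (1) give
  \begin{equation*}
    |\nabla S_t^{\alpha+1}(y)| \ll (t+T) \max_{B(y, 1/(t+T))} G_t \ll (t+T) A_t(x) e^{Dt/T}.
  \end{equation*}

  \smallskip
  \emph{Part (3).}
  Fix $R$, let $t \to \infty$, and allow implied constants to depend on $R$.
  All estimates are uniform for $x \in F$ and $y \in B(x,R/t)$.
  By~\eqref{eq:density} we have $|B(x,2R/t) \setminus E_1| = o(t^{-d})$, so there is a point $y' \in E_1$ with $\dist(y,y') = o(1/t)$.
  Apply Lemma~\ref{lem:local} at $y'$ with $r = 8KR/t$.
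  The ball $B(y',r/4)$ contains $x$, and $G_t \ll A_t(x)$ on $B(y',r)$ by part (1).
  Therefore
  \begin{equation*}
    A_t(x) \leq G_t(x) \ll A_{t/2}(y') + o(1) A_t(x).
  \end{equation*}
  Since $y' \in E$, we deduce that
  \begin{equation*}
    S_t^{\alpha+1}(y') = A_t(y') \geq 2^{-\gamma} A_{t/2}(y') \gg A_t(x).
  \end{equation*}
  Part (2) with $T = t/(2R)$ shows that $S_t^{\alpha+1}(y) - S_t^{\alpha+1}(y') = o(A_t(x))$.
  Hence $S_t^{\alpha+1}(y) \geq c_R A_t(x)$ for large $t$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG}
Yu.~A. Brudnyi and M.~I. Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 37 (1973), 344--355.

\bibitem{Calderon}
A.~P. Calder\'on, On the behaviour of harmonic functions at the boundary, \emph{Trans. Amer. Math. Soc.} 68 (1950), 47--54.

\bibitem{Carleson}
L.~Carleson, On the existence of boundary values for harmonic functions in several variables, \emph{Ark. Mat.} 4 (1962), 393--399.

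\bibitem{DF}
H.~Donnelly and C.~Fefferman, Nodal sets of eigenfunctions on Riemannian manifolds, \emph{Invent. Math.} 93 (1988), 161--183.

\bibitem{Gevorkyan}
G.~G. Gevorkyan, On the convergence of Franklin series to $+\infty$, \emph{Math. Notes} 106 (2019).

\bibitem{Gundy}
R.~F. Gundy, Martingale theory and pointwise convergence of certain orthogonal series, \emph{Trans. Amer. Math. Soc.} 124 (1966), 228--248.

\bibitem{HKLW}
T.~A. Hulse, C.~I. Kuan, D.~Lowry-Duda and A.~Walker, Sign changes of coefficients and sums of coefficients of $L$-functions, \emph{J. Number Theory} 177 (2017), 112--135.

\bibitem{JL}
D.~Jerison and G.~Lebeau, Nodal sets of sums of eigenfunctions, in \emph{Harmonic Analysis and Partial Differential Equations}, Univ. Chicago Press, 1999, 223--239.

\bibitem{Konyagin}
S.~V. Konyagin, Limits of indeterminacy of trigonometric series, \emph{Mat. Zametki} 44 (1988), no.~6.

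\bibitem{LZ}
G.~Lebeau and E.~Zuazua, Null-controllability of a system of linear thermoelasticity, \emph{Arch. Rational Mech. Anal.} 141 (1998), 297--329.

\bibitem{Lin}
F.-H. Lin, Nodal sets of solutions of elliptic and parabolic equations, \emph{Comm. Pure Appl. Math.} 44 (1991), 287--308.

\bibitem{Luzin}
N.~N. Luzin, \emph{The Integral and the Trigonometric Series}, Moscow, 1915; reprinted by GITTL, Moscow--Leningrad, 1951.

\bibitem{LP}
N.~Lusin and I.~Priwaloff, Sur l'unicit\'e et la multiplicit\'e des fonctions analytiques, \emph{Ann. Sci. \'Ecole Norm. Sup.} 42 (1925), 143--191.

\bibitem{Menshov}
D.~E. Menshov, On convergence in measure of trigonometric series, \emph{Trudy Mat. Inst. Steklov.} 32 (1950).

\bibitem{MN}
C.~B. Morrey and L.~Nirenberg, On the analyticity of the solutions of linear elliptic systems of partial differential equations, \emph{Comm. Pure Appl. Math.} 10 (1957), 271--290.

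\bibitem{OT}
R.~I. Ovsepyan and A.~A. Talalyan, Convergence of orthogonal series to $+\infty$, \emph{Mat. Zametki} 8 (1970).

\bibitem{TA}
A.~A. Talalyan and F.~G. Arutyunyan, On the convergence of Haar series to $+\infty$, \emph{Mat. Sb.} 66 (1965), 240--247.

\bibitem{Zworski}
M.~Zworski, \emph{Semiclassical Analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\bibitem{Zygmund}
A.~Zygmund, \emph{Trigonometric Series}, 2nd ed., Cambridge Univ. Press, 1959.

\end{thebibliography}

\end{document}
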